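\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Perfect powers on the twisted Fermat cubic without modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reynolds proved that only finitely many multiples of a non-integral, non-torsion point on $u^3+v^3=d$ have a perfect power as denominator. A proof is given which uses no Frey curve, Galois representation or modular form. The exponent is bounded by counting: one $l$th power would put more points on some curves of genus $(l-1)/2$ than Mumford's gap principle allows. The argument applies to every elliptic divisibility sequence whose first term exceeds $1$.
\end{abstract}

\maketitle

\section{Introduction}

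Let $E/\mathbb{Q}$ be an elliptic curve, given by a Weierstrass equation with integer coefficients, and let $P \in E(\mathbb{Q})$ have infinite order. Writing
\[
x(nP)=A_n/B_n^2
\]
in lowest terms, with $B_n>0$, defines the \emph{elliptic divisibility sequence} $(B_n)$. A similar sequence comes from a non-torsion rational point $P$ on the twisted Fermat cubic
\[
C: u^3+v^3=d,
\]
where $d$ is a cube-free integer and the identity is $[1,-1,0]$. Its terms are the positive integers $W_m$ for which
\[
mP=\left(\frac{U_m}{W_m},\frac{V_m}{W_m}\right)
\]
in lowest terms. Primitive divisors of $(W_m)$ are studied in \cite{EIS} and its prime terms in \cite{EPS}. The subject here is its perfect powers.

\subsection{Finiteness}
We give a new proof of the main theorem of \cite{Rey}.

\begin{thm}[Reynolds] \label{finite}
Suppose that $W_1>1$. Then $W_m$ is a perfect power for only finitely many $m$.
\end{thm}

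For each fixed exponent this follows quickly from Faltings' theorem, so the problem is to bound the exponent. Reynolds does so with Billerey's Frey curve \cite{Bil}. His bound therefore rests on the modularity theorem, Ribet's level lowering and Mazur's isogeny theorem. It also needs either the primitive divisor theorem of \cite{EIS} or the Thue--Mahler theorem. The extensions to other curves in \cite{Rey2, Alf, NS} use the modular method as well. We use none of these results, and prove the following.

\begin{thm} \label{bound}
Let $(B_n)$ be an elliptic divisibility sequence with $B_1>1$. For every sufficiently large prime $l$, no term of $(B_n)$ is an $l$th power.
\end{thm}

Everest, Reynolds and Stevens \cite{ERS} showed that, for each fixed $l>1$, finitely many terms of $(B_n)$ are $l$th powers. So Theorem \ref{bound} also shows that $(B_n)$ has finitely many perfect powers whenever $B_1>1$. Nowroozi and Siksek \cite{NS} proved this when $E$ has positive discriminant and $P$ lies on the identity component of $E(\mathbb{R})$. For the general case they assumed conjectures from the Langlands programme.

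\subsection{Counting}
Suppose that $B_m$ is an $l$th power. For any fixed $s$, once $l$ is large, there are $s$ primes which each divide $m$ at least $l/2$ times. This gives $(l/2)^s$ divisors of $m$, and each yields a solution of an equation
\[
t(1-t)=cw^l
\]
over a fixed number field. On the Jacobian of such a curve, solutions of similar height make angles not much smaller than a right angle. That leaves room for only $O(l^{s_0})$ of them, where $s_0$ does not depend on $s$. Taking $s>s_0$ finishes the proof.

The simplification lies in what has to be assumed. Apart from textbook facts about curves and number fields, Theorem \ref{bound} needs only the Mordell--Weil theorem with its $2$-descent and N\'eron's formula for the height pairing. Faltings' theorem is still used for the finitely many remaining exponents. The explicit results for even $W_1$ in \cite{Rey} are not reproved.

Several ideas are borrowed. It is Reynolds' observation that a prime dividing the first term must divide $m$ to a high power. In \cite{Rey2} he iterates it in an example, and he also uses division polynomials much as in Lemma \ref{torsion}. The gap principle is Mumford's \cite{Mum}, and such principles are combined with sphere packing in, for example, \cite{HV, Alp}. Closest to our count is the much deeper explicit Mordell theorem of Yu, Yuan and Zhou \cite{YYZ}, which bounds the number of rational points polynomially in the genus $g$ when the rank is $O(g)$. It influenced the argument but is not used. Turning one solution into too many points on an auxiliary curve is also the strategy of Pratt \cite{Pra} for Erd\H{o}s--Selfridge curves.

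\section{Properties of elliptic divisibility sequences}

Let $h$ be the absolute logarithmic Weil height. Since $P$ has positive canonical height, there is a constant $\kappa>0$ with
\begin{equation} \label{growth}
h(x(nP))=\kappa n^2+O(1).
\end{equation}
For a prime $q$, multiplication by $q$ acts on $x$-coordinates by
\begin{equation} \label{mult}
x \longmapsto \frac{\phi_q(x)}{\psi_q^2(x)}, \qquad \psi_q^2(x)=q^2\prod_{R \in E[q],\ R \ne O}(x-x(R)).
\end{equation}
Here $\phi_q \in \mathbb{Z}[x]$ is monic of degree $q^2$, and is coprime to $\psi_q^2$ modulo every prime not dividing the discriminant $\Delta$ of the Weierstrass equation. See Theorem VIII.9.3 and Exercise 3.7 in \cite{Sil}.

\begin{lem} \label{val}
If a prime $p$ divides $B_n$ then, for all $k \ge 1$,
\[
\ord_p(B_n) \le \ord_p(B_{kn}) \le \ord_p(B_{2n})+\ord_p(k),
\]
with equality on the left when $p \nmid k$.
\end{lem}

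\begin{proof}
The multiples of $nP$ lie in the formal group of the Weierstrass equation over $\mathbb{Z}_p$. Its parameter $z=-x/y$ has order $\ord_p(B_{kn})$ at $knP$. In $\mathbb{Z}_p[[z]]$ we have $[k]z \equiv kz \bmod z^2$ and $[p]z \equiv pz \bmod (pz^2,z^p)$; see Chapter IV of \cite{Sil}. So multiplication by an integer prime to $p$ preserves $\ord_p(z)$. Multiplication by $p$ increases it, and does so by exactly $1$ unless $p=2$ and $\ord_2(z)=1$. This exception cannot occur at a multiple of $2nP$, so
$\ord_p(B_{kn}) \le \ord_p(B_{2kn})=\ord_p(B_{2n})+\ord_p(k)$.
\end{proof}

\begin{lem} \label{primes}
For each prime $q$, infinitely many primes divide some term $B_{q^k}$.
\end{lem}

\begin{proof}
Otherwise Lemma \ref{val} gives $\log B_{q^k}=O(k)$, so $|x(q^kP)| \to \infty$ by (\ref{growth}). But the map (\ref{mult}) is asymptotic to $x/q^2$ for large $|x|$, so $|x(q^kP)|$ is then eventually decreasing, a contradiction.
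\end{proof}

Let $K=\mathbb{Q}(E[q])$ and let $\nu \nmid q\Delta$ be a finite place of $K$. Reduction at $\nu$ is injective on $E[q]$ (Proposition VII.3.1 in \cite{Sil}). Hence the roots of $\psi_q^2$ are integral at $\nu$, and distinct roots remain distinct modulo $\nu$.

\begin{lem} \label{torsion}
With $\nu$ as above, let $e$ be a root of $\psi_q^2$ with $\ord_\nu(x(nP)-e)>0$. Then $\nu \nmid B_n$, and $\ord_\nu(x(nP)-e)$ equals $\ord_\nu(B_{qn})$ or $2\ord_\nu(B_{qn})$.
\end{lem}

\begin{proof}
The number $x=x(nP)$ is integral at $\nu$, so $\nu \nmid B_n$. As $\psi_q^2(x)$ vanishes modulo $\nu$, the numerator $\phi_q(x)$ in (\ref{mult}) is a unit. So is every factor of the denominator except $x-e$, which occurs once or twice. The order of that denominator is therefore $2\ord_\nu(B_{qn})$, and the claim follows.
\end{proof}

\section{The counting approach to Diophantine equations}

This section, which does not involve $E$, proves the following.

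\begin{prop} \label{count}
Let $K$ be a number field and $S$ a finite set of its places, containing the infinite ones. Let $l$ be a prime, sufficiently large in terms of $K$ and $S$. For every $S$-unit $c$ and every $H \ge l^2$, at most $l^3$ elements $t \in K$ satisfy
\[
t(1-t) \in c\,(K^*)^l \quad \text{and} \quad H \le h(t) \le 2H.
\]
\end{prop}

Two classical results are needed. For a place $\nu$ of a number field $F$, let $|\cdot|_\nu$ extend the usual real or $p$-adic absolute value, and put $n_\nu=[F_\nu:\mathbb{Q}_\nu]/[F:\mathbb{Q}]$. Thus $h(a)=\sum_\nu n_\nu \log^+|a|_\nu$. The N\'eron--Tate pairing $\langle \cdot,\cdot \rangle$ on the Jacobian $J$ of a curve is an inner product on $J(\bar{\mathbb{Q}}) \otimes \mathbb{R}$.

\begin{thm}[N\'eron's formula] \label{neron}
Let $X/F$ be a smooth projective curve. Let $D$ and $D'$ be divisors of degree $0$ with disjoint supports in $X(F)$. Then
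$\langle D,D' \rangle=\sum_\nu n_\nu \langle D,D' \rangle_\nu$,
where the local symbols are biadditive and have these properties.
\begin{enumerate}[(i)]
\item If $D'=\dv(f)$ then $\langle D,D' \rangle_\nu=\log|f(D)|_\nu$.
\item If $\nu$ is infinite then $\langle D,D' \rangle_\nu=g(D')$, where $g$ is a Green's function for $D$. This means that $g-\ord_Q(D)\log|z|$ is harmonic near each $Q \in X(\mathbb{C})$, for $z$ a local coordinate at $Q$.
\item If $\nu$ is finite, with uniformizer $\pi$, then $\langle D,D' \rangle_\nu=((D+\Phi) \cdot D')\log|\pi|_\nu$. The intersection is taken on a regular proper model at $\nu$, points are identified with sections, and $\Phi$ is any vertical $\mathbb{Q}$-divisor making $D+\Phi$ orthogonal to all components of the special fibre.
\end{enumerate}
\end{thm}

\begin{proof}
This goes back to \cite{Ner}. For the form stated, see Sections 2--4 of \cite{Gro}.
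\end{proof}

\begin{thm}[Mordell--Weil and $2$-descent] \label{descent}
Let $S'$ be a finite set of places of a number field $K$, containing those above $2$ and $\infty$. Let $f \in K[Y]$ be monic of odd degree, with $S'$-integral coefficients and $S'$-unit discriminant. If $J$ is the Jacobian of $Z^2=f(Y)$ then $J(K)$ is finitely generated, and $J(K)/2J(K)$ embeds in $\prod_L L(S',2)$. Here $L$ runs over the field factors of $K[Y]/(f)$, and $L(S',2)$ is the group of classes in $L^*/(L^*)^2$ with even order at all places not above $S'$.
\end{thm}

\begin{proof}
See \cite{Sch}.
\end{proof}

\subsection{A gap principle for the curve $w^l=t(1-t)$}
Let $l \ge 7$ be prime and let $X$ be the smooth projective curve $w^l=t(1-t)$. The function $t$ makes $X$ a cyclic cover of the line, with group generated by $\sigma:w \mapsto \zeta_l w$. The cover is totally ramified at the points $T_0,T_1,T_\infty$ above $0,1,\infty$ and unramified elsewhere, and
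\[
\dv(t)=l(T_0-T_\infty), \qquad \dv(1-1/t)=l(T_1-T_0).
\]
Let $Q \ne Q'$ be points of $X$ other than these three, defined over a number field $F$ containing $\zeta_l$. Write $a=t(Q)$ and $a'=t(Q')$. Put $\epsilon_\nu=2$ for infinite $\nu$ and $\epsilon_\nu=0$ for finite $\nu$, so that $\sum_\nu n_\nu\epsilon_\nu=2$.

\begin{lem} \label{local}
At every place $\nu$ of $F$,
\[
\langle Q-T_\infty,Q'-T_0 \rangle_\nu \le \frac1l\log^+|a'/a|_\nu+\epsilon_\nu.
\]
\end{lem}

\begin{proof}
\emph{Infinite places.} Let $g_0$ be the Green's function for $Q-T_\infty$ with $g_0(T_0)=0$, so that the symbol equals $g_0(Q')$. Then
\[
g_\infty=g_0-\frac1l\log|t/a|
\]
is a Green's function for $Q-T_0$. We have $\sum_{k=0}^{l-1} g_0 \circ \sigma^k=\log|1-t/a|$, since the difference is harmonic on $X(\mathbb{C})$ and vanishes at $T_0$. Hence $\sum_k g_\infty \circ \sigma^k=\log|1-a/t|$, and so $g_\infty(T_\infty)=0$.

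The two functions agree on the set $|t|=|a|$. Let $M$ be their maximum there. Now $g_0$ is subharmonic away from $T_\infty$, and $g_\infty$ is subharmonic away from $T_0$. By the maximum principle, $g_0 \le M$ where $|t| \le |a|$, and $g_\infty \le M$ where $|t| \ge |a|$. It remains to show that $M \le 2$.

Suppose that $|a| \le 1$. The region $|t|<|a|$ is then a unit disc with coordinate $z=(t/a)^{1/l}$. On it $M-g_0$ is harmonic and non-negative, with value $M$ at the centre. Harnack's inequality gives $M-g_0 \ge M(1-r)/(1+r)$ on the circle $|z|=r<1$. The maximum principle for $g_\infty$ outside that circle now gives
\[
M \le \max_{|z|=r}g_\infty \le M-M\,\frac{1-r}{1+r}+\log\frac1r.
\]
So $M \le \frac{1+r}{1-r}\log\frac1r$, which tends to $2$ as $r \to 1$. If $|a|>1$, exchange $g_0$ and $g_\infty$ and use the disc $|t|>|a|$ with coordinate $(a/t)^{1/l}$.

\emph{Finite places.} Over the valuation ring, complete $w^l=t(1-t)$ to a double cover of the projective $w$-line by adding the chart
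\[
\xi=\eta\,(\xi^{(l+1)/2}-\eta), \qquad \xi=1/w, \quad \eta=t\,\xi^{(l+1)/2}.
\]
The special fibre is integral because $l$ is odd, and the model is smooth along the disjoint sections $T_0$ and $T_\infty$. Resolve its singularities. The exceptional curves miss $T_0$ and $T_\infty$, and their intersection matrix is negative definite (Sections 8.3 and 9.1 of \cite{Liu}). So there is a rational combination $\Phi$ of them such that $Q+\Phi$ is orthogonal to each of them. Having degree $0$, the divisor $Q-T_\infty+\Phi$ is also orthogonal to the one remaining component. If $\Phi_-$ is the negative part of $\Phi$ then $-\Phi_-^2 \le \Phi \cdot \Phi_-=-Q \cdot \Phi_- \le 0$, so $\Phi_-=0$. Therefore
\[
I:=(Q-T_\infty+\Phi) \cdot (Q'-T_0) \ge Q \cdot Q'-Q \cdot T_0-Q' \cdot T_\infty.
\]

Put $b=\ord_\nu(a)/l$ and $b'=\ord_\nu(a')/l$, and write $b_\pm=\max(\pm b,0)$. On the model $t$ is a unit away from $T_0$ and $T_\infty$. Hence $Q \cdot T_0=b_+$ and $Q \cdot T_\infty=b_-$, and likewise for $Q'$. Two sections which agree with a third modulo $\pi^j$ agree with each other modulo $\pi^j$. So
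$Q \cdot Q' \ge \min(b_+,b'_+)+\min(b_-,b'_-)$,
at most one of these minima being non-zero. It follows that
\[
I \ge -(b_+-b'_+)_+-(b'_--b_-)_+=-(b-b')_+.
\]
Multiplying by $\log|\pi|_\nu<0$ gives the result.
\end{proof}

Write $[Q]$ for the class of $Q-T_\infty$ in the Jacobian. Summing the lemma over all places gives Mumford's inequality with explicit constants.

\begin{lem} \label{gap}
We have
\[
\langle [Q],[Q'] \rangle \le \frac{h(a)+h(a')}{l}+2, \qquad
\langle [Q],[Q] \rangle \ge \Big(1-\frac1l\Big)h(a)-2l.
\]
\end{lem}

\begin{proof}
The first inequality follows from Lemma \ref{local}, because $T_0-T_\infty$ is torsion and $h(a'/a) \le h(a)+h(a')$.

For the second, take $Q'=\sigma^kQ$ with $0<k<l$, so that $a'=a$. Lemma \ref{local} gives $\langle Q-T_\infty,Q'-T_0 \rangle_\nu \le \epsilon_\nu$. By the symmetry $t \mapsto 1-t$, the same bound holds with $T_1$ in place of $T_0$. By Theorem \ref{neron}(i), the first symbol minus the second is $\frac1l\log|1-1/a|_\nu$. Thus
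\[
\langle Q-T_\infty,Q'-T_0 \rangle_\nu \le \epsilon_\nu+\frac1l\min(0,\log|1-1/a|_\nu),
\]
and summing gives
\[
\langle [Q],[\sigma^kQ] \rangle \le 2-\frac{h(1-1/a)}{l} \le 2-\frac{h(a)-\log 2}{l}.
\]
Now add these inequalities for $0<k<l$. The divisor of $t-a$ shows that $\sum_{0<k<l}[\sigma^kQ]=-[Q]$.
\end{proof}

\subsection{Counting points of similar height}

\begin{lem} \label{rank}
Let $K$, $S$ and $c$ be as in Proposition \ref{count}. The Jacobian of the curve $cw^l=t(1-t)$ has rank $O(l\log l)$ over $K$, with a constant depending only on $K$ and $S$.
\end{lem}

\begin{proof}
Putting $Y=-4cw$ and $Z=(4c)^{(l-1)/2}(2t-1)$ gives $Z^2=Y^l+(4c)^{l-1}$. Apply Theorem \ref{descent}, where $S'$ consists of $S$ and the places above $2l$. Let $L$ be one of the field factors, with degree $r$ over $\mathbb{Q}$, discriminant $\Delta_L$ and class number $h_L$. Since $\#S'=O(1)$, the unit theorem gives $\dim_{\mathbb{F}_2} L(S',2) \le O(r)+\log_2 h_L$.

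By Minkowski's bound each ideal class contains an ideal of norm at most $|\Delta_L|^{1/2}$, so $h_L \le \zeta_L(2)|\Delta_L| \le 2^r|\Delta_L|$. The standard bound for the different (Theorem III.2.6 in \cite{Neu}) gives $|\Delta_L| \le \prod_p (pr)^r$, taken over the primes which ramify in $L$. These lie in the union of $\{l\}$ and a fixed finite set, and $r=O(l)$. Hence $\dim_{\mathbb{F}_2} L(S',2)=O(r\log l)$. The degrees $r$ add up to $l[K:\mathbb{Q}]$.
\end{proof}

The next lemma is a simple case of the polynomial method for spherical codes \cite{DGS}.

\begin{lem} \label{code}
Let $0<\alpha \le 1$ and $2\alpha^2\rho \le 1$. If unit vectors $x_1,\ldots,x_N \in \mathbb{R}^\rho$ satisfy $x_i \cdot x_j \le \alpha$ for all $i \ne j$, then $N \le 4\rho/\alpha$.
\end{lem}

\begin{proof}
Put $z_{ij}=x_i \cdot x_j$. Then $\sum_{i,j} z_{ij}^3=|\sum_i x_i^{\otimes 3}|^2 \ge 0$. The symmetric matrix $(z_{ij})$ has trace $N$ and rank at most $\rho$, so $\sum_{i,j} z_{ij}^2 \ge N^2/\rho$. The polynomial
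\[
f(z)=(z-\alpha)(z+2\alpha)^2=z^3+3\alpha z^2-4\alpha^3
\]
satisfies $f(1) \le 4$, and $f(z) \le 0$ for $z \le \alpha$. Hence
\[
4N \ge \sum_{i,j}f(z_{ij}) \ge \alpha N^2(3/\rho-4\alpha^2) \ge \alpha N^2/\rho. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Suppose that $N$ distinct values of $t$ satisfy the conditions. They give $K$-rational points on $cw^l=t(1-t)$, and the isomorphism $w \mapsto c^{1/l}w$ carries these to points $Q_1,\ldots,Q_N$ of $X$. By Lemma \ref{rank}, the classes $[Q_i]$ span a real vector space of dimension $\rho=O(l\log l)$. Since $H \ge l^2$, Lemma \ref{gap} gives
\[
\langle [Q_i],[Q_i] \rangle \ge H/2, \qquad \langle [Q_i],[Q_j] \rangle \le 5H/l \quad (i \ne j).
\]
Scale the classes to unit length and take $\alpha=10/l$. For large $l$ we have $\rho \le l^2/200$, so Lemma \ref{code} applies and gives $N \le 4\rho/\alpha \le l^3$.
\end{proof}

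\section{Proof of Theorem \ref{bound}}

\begin{proof}[Proof of Theorem \ref{bound}]
Fix a prime $q \mid B_1$ and let $K=\mathbb{Q}(E[q])$. Choose a finite set $S$ of places of $K$, containing the infinite places and those dividing $q\Delta$, such that the ring $\mathcal{O}_S$ of $S$-integers is principal. Put $s=\#S+5$. By Lemmas \ref{val} and \ref{primes}, we can fix $k$ and distinct primes $p_1,\ldots,p_s$, all different from $q$, which divide $B_{q^k}$. Implied constants may depend on these choices, but not on $l$ or $m$.

Suppose that $B_m$ is an $l$th power, with $l$ a large prime. By Lemma \ref{val}, $q \mid B_m$ and
\[
l \le \ord_q(B_m) \le \ord_q(m)+O(1).
\]
In particular $q^{k+1} \mid m$. Applying the lemma again, each $p_i$ divides $B_m$ and
\[
l \le \ord_{p_i}(B_m) \le \ord_{p_i}(m)+O(1).
\]
Hence the numbers
\begin{equation} \label{box}
n=\frac{m}{q\,p_1^{j_1} \cdots p_s^{j_s}}, \qquad 0 \le j_1,\ldots,j_s \le l/2,
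\end{equation}
are integers divisible by $q^k$, and each is at least $2^{l/2}$. There are at least $(l/2)^s$ of them.

The polynomial $\psi_q^2$ has at least three distinct roots. Fix three, $e_0,e_1,e_2$, and for $n$ as in (\ref{box}) put $x=x(nP)$ and
\[
t_n=\frac{(e_1-e_2)(x-e_0)}{(e_1-e_0)(x-e_2)}, \qquad \text{so that} \qquad
1-t_n=\frac{(e_2-e_0)(x-e_1)}{(e_1-e_0)(x-e_2)}.
\]
Since $P$ has infinite order, the $t_n$ are distinct elements of $K \setminus \{0,1\}$.

We claim that $l \mid \ord_\nu(t_n(1-t_n))$ for every $\nu \notin S$. The differences $e_i-e_j$ are units at $\nu$. If $\ord_\nu(x)<0$ then $t_n$ and $1-t_n$ are units too. Otherwise each $x-e_i$ is integral at $\nu$. Suppose that $\ord_\nu(x-e_i)>0$. By Lemma \ref{torsion}, this order is a multiple of $\ord_\nu(B_{qn})>0$, and $\nu \nmid B_n$. All of $p_1,\ldots,p_s$ divide $B_n$, so $\nu$ does not divide $m/(qn)$. Lemma \ref{val} now gives $\ord_\nu(B_{qn})=\ord_\nu(B_m)$, which is a multiple of $l$. This proves the claim.

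As $\mathcal{O}_S$ is principal, $t_n(1-t_n) \in c\,(K^*)^l$ for some $S$-unit $c$. Modulo $l$th powers there are at most $l^{\#S}$ choices of $c$. By (\ref{growth}), $h(t_n)=\kappa n^2+O(1)$. So these heights exceed $l^2$, and the ratio of any two is at most $2(p_1 \cdots p_s)^l$. They are therefore covered by $O(l)$ intervals $[H,2H]$ with $H \ge l^2$. Proposition \ref{count} gives
\[
(l/2)^s \le l^{\#S} \cdot O(l) \cdot l^3=O(l^{s-1}),
\]
which bounds $l$.
\end{proof}

\section{Proof of Theorem \ref{finite}}

\begin{proof}[Proof of Theorem \ref{finite}]
The classical $3$-isogeny $(u,v) \mapsto (-uv,u^3)$ maps $C$ to
\[
E: y^2-dy=x^3.
\]
The image of $mP$ has $x$-coordinate $-U_mV_m/W_m^2$. This is in lowest terms, because $U_m^3+V_m^3=dW_m^3$ shows that a prime dividing $W_m$ and one of $U_m,V_m$ would divide all three. So $(W_m)$ is an elliptic divisibility sequence on $E$, and Theorem \ref{bound} leaves finitely many prime exponents $l$.

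For fixed $l$ the argument is the usual one (compare \cite{DG, ERS}). Suppose that $W_m$ is an $l$th power and let $\omega$ be a primitive cube root of unity. Since $d$ is cube-free, $\gcd(U_m,V_m)=1$. So the three factors $U_m+\omega^iV_m$ of $dW_m^3$ are pairwise coprime away from $3$ in the principal ideal domain $\mathbb{Z}[\omega]$. Hence $U_m+\omega^iV_m=c_i\beta_i^{3l}$ for $i=0,1,2$, where $\beta_i \in \mathbb{Z}[\omega]$ and the non-zero $c_i$ lie in a finite set depending only on $d$ and $l$. The identity $\sum_i \omega^i(U_m+\omega^iV_m)=0$ becomes
\[
c_0\beta_0^{3l}+\omega c_1\beta_1^{3l}+\omega^2c_2\beta_2^{3l}=0.
\]
This is one of finitely many smooth plane curves of degree $3l \ge 6$. Each has genus greater than $1$, and so has finitely many points over $\mathbb{Q}(\omega)$ by Faltings' theorem \cite{Fal}. The point $[\beta_0,\beta_1,\beta_2]$ determines the ratio $U_m:V_m$, which determines the rational point $mP$ on $C$, and hence $m$.
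\end{proof}

\end{document}
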